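\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath,hyperref}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\pa}{\partial}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Int}{\operatorname{int}}

\title[Homotopy four-spheres with one Lagrangian double point]{Every homotopy four-sphere has a Lagrangian immersion with one double point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every smooth homotopy $4$-sphere has an exact Lagrangian immersion into $\C^4$ whose only self-intersection is a transverse double point. In higher even dimensions, by a theorem of Ekholm and Smith, no exotic sphere has one. More generally, we compute the minimal number of transverse double points for all closed orientable $4$-manifolds. The main tool is a Lagrangian Whitney trick which does not use loose Legendrians. We also show that, in dimensions at least three, one possibly degenerate double point always suffices.
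\end{abstract}
\maketitle

\section{Introduction}

\subsection{The main result}
Throughout, $K$ is a closed connected smooth $n$-manifold. An immersion $f\colon K\to\C^n$ is \emph{exact Lagrangian} if $f^*\sum y_j\,dx_j$ is exact. By theorems of Gromov \cite{Gr1,Gr2}, such immersions exist precisely when $TK\otimes\C$ is trivial, and they are never injective. Call $f$ \emph{self-transverse} if all its self-intersections are transverse double points. Let $s(K)$ be the least number of double points of a self-transverse exact Lagrangian immersion. The Whitney sphere shows that $s(S^n)=1$.

Ekholm and Smith \cite{ES1} proved that if $K$ is orientable of even dimension $n>4$, with $s(K)=1$ and $\chi(K)\ne-2$, then $K$ is diffeomorphic to $S^n$. We settle dimension four, where the same hypotheses characterize the \emph{topological} sphere.

\begin{Theorem}\label{Thm:Sphere}
Let $K$ be a closed orientable $4$-manifold with $\chi(K)\neq-2$. Then $K$ has a self-transverse exact Lagrangian immersion into $\C^4$ with exactly one double point if and only if $K$ is homeomorphic to $S^4$.
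\end{Theorem}

So for $n=4$ the statement of \cite{ES1} is equivalent to the smooth Poincar\'e conjecture. In particular it fails for the exotic $4$-spheres announced in \cite{OA}. Our proofs do not use that announcement.

A closed orientable $4$-manifold has trivial complexified tangent bundle exactly when $p_1=0$, that is, when its signature vanishes. Theorem \ref{Thm:Sphere} is a case of the following computation, which therefore covers all orientable $4$-manifolds for which $s$ is defined.

\begin{Theorem}\label{Thm:Main}
Let $K$ be a closed orientable $4$-manifold of signature zero. Then
\[
s(K)=\begin{cases}
\frac12|\chi(K)|&\text{if }\chi(K)<0\text{ or }\pi_1(K)=1,\\[2pt]
\frac12\chi(K)+2&\text{otherwise.}
\end{cases}
\]
\end{Theorem}

\begin{Example}
For $m\ge4$, the manifold $\#_{2m+1}(\C P^2\#\overline{\C P}{}^2)$ has infinitely many smooth structures \cite{BH}. All of them have $s=2m+2$.
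\end{Example}

\subsection{Context}
The theorem of \cite{ES1}, like Abouzaid's theorem on cotangent bundles of spheres \cite{Ab}, shows that Lagrangian submanifolds are sensitive to smooth structure. See \cite{ES2} for odd dimensions and \cite{AG} for a recent approach to Lagrangian homotopy spheres through generating functions. In the opposite direction, Ekholm, Eliashberg, Murphy and Smith \cite{EEMS} used loose Legendrians \cite{Mu} and Lagrangian caps \cite{EM} to prove the following.

\begin{Theorem}[\cite{EEMS}]\label{Thm:EEMS}
Let $K$ be orientable of even dimension, with $TK\otimes\C$ trivial. If $\chi(K)<0$ then $s(K)=\frac12|\chi(K)|$. If $\chi(K)\geq0$ then $s(K)$ equals $\frac12\chi(K)$ or $\frac12\chi(K)+2$.
\end{Theorem}

The last alternative is where rigidity meets flexibility. An immersion with $\frac12\chi(K)$ double points has a Legendrian lift whose contact homology algebra has an augmentation. The lift is therefore not loose, and the $h$-principle of \cite{EEMS} cannot produce it. For spin manifolds, $s(K)=\frac12\chi(K)$ forces $\pi_1(K)=1$ \cite[Theorem 1.4]{EEMS}, and for $n>4$ it also restricts the smooth structure \cite{ES1}. Theorem \ref{Thm:Main} decides the alternative completely for $n=4$. We do not decide it in higher dimensions.

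\subsection{About the proof}
Let $K$ be simply connected of signature zero. By Wall's theorem it is $h$-cobordant to a connected sum $K_0$ of $S^2$-bundles over $S^2$, which has an immersion with $\frac12\chi(K)$ double points. Attaching the handles of the $h$-cobordism to that immersion creates one double point per handle. These must be cancelled in pairs, although the handles themselves need not cancel.

The key observation is that a neighbourhood of the attaching and belt spheres in the middle level remembers only their signed intersection points. It therefore also occurs in a trivial cobordism, obtained from cancelling pairs by finger moves. We use the trivial cobordism as a local model, and arrange that the new self-intersections form a graph $\Theta$. A graph cannot be knotted in a simply connected $4$-manifold. Hence the Whitney discs of the model embed in $K$, once for each of the two sheets through $\Theta$. The two copies of a disc are then joined by an isotropic $3$-ball in $\C^4$, which misses the rest of $K$ because $3+4<8$. Near these balls the two sheets are graphs of exact forms, and Morse theory separates them.

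The handle attachment is a version of Legendrian ambient surgery \cite{BST,DR}, and the isotropic balls come from Gromov's $h$-principle \cite{Gr2}. Lyapunov functions which are constant on an invariant set are due to Conley \cite{Co}. Enlarging an intersection to a graph by means of subcritical flexibility appears, for a different purpose, in \cite{BHS}.

\subsection{Embeddings and degenerate double points}
The Legendrian lift and the Lagrange surgery of \cite[Section 2]{ES1}, applied to the immersions of Theorem \ref{Thm:Sphere}, give the following.

\begin{Corollary}
Every homotopy $4$-sphere $\Sigma$ has a Legendrian embedding in $\R^9$ with a single, non-degenerate, Reeb chord. Moreover $\Sigma\#(S^1\times S^3)$ has a monotone Lagrangian embedding in $\C^4$ of minimal Maslov number $4$.
\end{Corollary}

Like the restriction on the dimension, the transversality hypothesis of \cite{ES1} cannot be dropped.

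\begin{Theorem}\label{Thm:Degenerate}
Let $n\geq3$ and let $TK\otimes\C$ be trivial. Then there is an exact Lagrangian immersion $K\to\C^n$ which identifies exactly one pair of points.
\end{Theorem}

This includes all exotic spheres. Its proof is independent of the others, and combines the theorem of \cite{EM} with an explicit local model.

\subsection{Organization of the paper}
Section \ref{Sec:Floer} gives the lower bound in Theorem \ref{Thm:Main}. Section \ref{Sec:Cob} states the attaching and cancellation results and deduces Theorems \ref{Thm:Sphere} and \ref{Thm:Main}. Those two results are proved in Sections \ref{Sec:Attach} and \ref{Sec:Cancel}, after preliminaries in Section \ref{Sec:Prelim}. Section \ref{Sec:Degenerate} proves Theorem \ref{Thm:Degenerate}.

\section{Restrictions from Legendrian homology}\label{Sec:Floer}

Let $K$ be orientable of even dimension and let $f$ be a self-transverse exact Lagrangian immersion. After a small perturbation its Legendrian lift is embedded, and the double points correspond to Reeb chords $c$. These have degrees $|c|\in\Z_2$, and by \cite[Section 2.1]{ES1}
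\begin{equation}\label{Eq:Euler}
\chi(K)=2\sum_c(-1)^{|c|}.
\end{equation}
In particular $s(K)\ge\frac12|\chi(K)|$. The next lemma is stated for spin manifolds in \cite[Theorem 1.4]{EEMS}. We check that coefficients in $\Z_2$ suffice.

\begin{Lemma}\label{Lem:Pi1}
If $s(K)=\frac12\chi(K)$, then $\pi=\pi_1(K)$ is trivial.
\end{Lemma}

\begin{proof}
By \eqref{Eq:Euler} all chords are even. The Legendrian homology algebra over $\Z_2$ then has zero differential, so it has an augmentation vanishing on all chords. Consider the lifted two-copy complex of \cite[Section 2]{ES2} for the universal cover $\tilde K$. It is an acyclic complex
\[
\tilde S\oplus\tilde C_{\mathrm{Morse}}\oplus\tilde L
\]
of free $\Z_2[\pi]$-modules, in which $\tilde S$ and $\tilde S\oplus\tilde C_{\mathrm{Morse}}$ are subcomplexes and $\tilde C_{\mathrm{Morse}}$ computes $H_*(\tilde K;\Z_2)$. It is graded by $\Z_2$, and by $\Z$ if the Maslov class vanishes. Since $n$ and all the $|c|$ are even, $\tilde S$ and $\tilde L$ lie in odd degree. Acyclicity gives an exact sequence of graded modules, up to shifts,
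\[
0\to\tilde L\to H_*(\tilde K;\Z_2)\to\tilde S\to0.
\]
So $H_*(\tilde K;\Z_2)$ is free. It contains the non-zero $\pi$-invariant class of a point, so $\pi$ is finite. Then the Maslov class vanishes and the sequence is $\Z$-graded. Hence $H_0(\tilde K;\Z_2)=\Z_2$ is itself free, and $\pi=1$.
\end{proof}

\section{Immersions from $h$-cobordisms}\label{Sec:Cob}

\subsection{Models}
A \emph{model} consists of a $4$-manifold $V$, a proper Morse function $\phi\colon V\to\R$, and a gradient-like vector field $\xi$ in the sense of \cite{Mi}, subject to the following conditions.
\begin{itemize}
\item There are finitely many critical points: points $y_i$ of index $2$ on the level $-1$, and points $x_j$ of index $3$ on the level $1$.
\item In $M=\phi^{-1}(0)$, the descending $2$-spheres $a_j$ of the $x_j$ are transverse to the ascending circles $b_i$ of the $y_i$.
\item $\xi\phi=1$ outside a compact set.
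\end{itemize}
Put $a=\bigcup a_j$ and $b=\bigcup b_i$. The bounded trajectories of $\xi$ form a finite graph $\Theta\subset V$. Its vertices are the critical points, and it has one edge through each point of $a\cap b$.

A \emph{Lyapunov function} is a proper smooth function $h\colon V\to\R$ such that $h$ and $dh$ vanish on $\Theta$ and $\xi h>0$ on $V\setminus\Theta$.

\begin{Lemma}\label{Lem:Lyap}
Every model has a Lyapunov function.
\end{Lemma}

\begin{proof}
Let $\Phi^t$ be the flow of $\xi$. Take a smooth function $\kappa$ with $\kappa=0$ on $(-\infty,1]$, $\kappa'>0$ on $(1,\infty)$, and $\kappa(t)=t$ for large $t$. If $c_m>0$ decrease fast enough, then
\[
h=\sum_{m\geq0}c_m\bigl(\kappa(\phi\circ\Phi^m)-\kappa(-\phi\circ\Phi^{-m})\bigr)
\]
converges with all derivatives on compact sets. Each term vanishes to infinite order on $\Theta$ and is non-decreasing along the flow. At any point off $\Theta$, some term has positive $\xi$-derivative. Since $\xi\phi$ is bounded, $\sum c_m\kappa(-\phi\circ\Phi^{-m})$ is bounded on $\{\phi\geq0\}$. So $h\to\infty$ as $\phi\to\infty$, and likewise at the other end.
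\end{proof}

A \emph{finger model} is obtained as follows. Take $V=S^3\times\R=\R^4\setminus0$ and create $m$ cancelling pairs $(y_i,x_i)$ in disjoint balls, so that $a_j\cap b_i$ consists of $\delta_{ij}$ points. Then $M\setminus a$ is a punctured $3$-sphere, and in particular is connected. Given integers $r_{ij}\geq0$, we can therefore push $b_i$ through $a_j$ by $r_{ij}$ finger moves, along disjoint arcs. Realize this isotopy by a change of $\xi$ \cite[Lemma 4.7]{Mi}. Each finger move creates two intersection points of opposite sign and a Whitney disc $\Delta_l\subset M$. These discs are disjoint and their interiors miss $a\cup b$. The finger moves can be undone in any neighbourhood of $\bigcup\Delta_l$.

\subsection{Surgeries associated to a model}
On $V\times\R$ consider
\[
\tilde\phi(q,u)=\phi(q)+u^2,\qquad\tilde\xi=\xi+u\,\pa_u .
\]
The critical points and their indices are those of $\phi$. The level $\tilde M=\tilde\phi^{-1}(0)$ contains descending $2$-spheres $A_j=a_j\times0$ and ascending $2$-spheres $B_i$ with equators $b_i\times0$. All have trivial normal bundle. Their unions $A$ and $B$ meet transversely in $(a\cap b)\times0$. At these points $T\tilde M=TM\oplus\R\pa_u$ and $TB=Tb\oplus\R\pa_u$, so with suitable orientations the intersection signs are those of $a\cap b$.

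Let $P\subset\tilde M$ be an open neighbourhood of $A\cup B$, and let $\iota\colon P\to N$ be an open embedding into a closed $4$-manifold. Write $N^-$ for the result of surgery on $N$ along $\iota(B)$, and $N^+$ for the result of surgery along $\iota(A)$. No framings need to be specified, since $\pi_2SO(2)=0$. If $V$ is open in $\R^4$, then $\tilde M$, like any hypersurface transverse to $\tilde\xi$, inherits an orientation and a spin structure from $\R^5$.

\subsection{Intersections along a graph}
We identify $V$ with the zero section of $T^*V$.

\begin{Definition}\label{Def:Theta}
Let $g$ be a Lyapunov function of a model. A Lagrangian immersion $f\colon K\to\C^4$ has a \emph{$\Theta$-intersection} modelled on $g$ if there are
\begin{itemize}
\item an open neighbourhood $T\subset T^*V$ of $\Theta$ and a symplectic embedding $\Psi\colon T\to\C^4$,
\item disjoint open embeddings $e_+,e_-$ into $K$ of a neighbourhood of $\Theta$ in $V$ which contains the projection of $T$,
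\end{itemize}
such that $f^{-1}(\Psi(T))$ consists exactly of the points $e_\pm(q)$ with $\pm dg(q)\in T$, and at these points
\begin{equation}\label{Eq:Sheets}
f(e_\pm(q))=\Psi(\pm dg(q)).
\end{equation}
Suppose that $K$ is simply connected and $V$ is open in $\R^4$. The $\Theta$-intersection is \emph{untwisted} if each of $e_\pm$ preserves orientation everywhere or reverses it everywhere, and if, when $K$ is spin, both pull its spin structure back to that of $\R^4$.
\end{Definition}

The two sheets meet exactly along $\Psi(\Theta)$. In the next two statements the immersions have no self-intersections other than those named.

\begin{Proposition}[Attaching]\label{Prop:Attach}
Take a model with a Lyapunov function $h$, and an embedding $\iota\colon P\to N$ as above. Suppose that $N^-$ is simply connected and has a Lagrangian immersion into $\C^4$ with $d$ transverse double points. Then $N^+$ has a Lagrangian immersion with $d$ transverse double points and a $\Theta$-intersection. The latter is modelled on the composite of $h$ with an increasing diffeomorphism of $\R$.

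Suppose in addition that $V$ is open in $\R^4$, that $N^+$ is simply connected, and that $\iota$ preserves orientation. If $N^+$ is not spin, or if $N$ is spin and $\iota$ preserves spin structures, then the $\Theta$-intersection is untwisted.
\end{Proposition}

\begin{Proposition}[Cancellation]\label{Prop:Cancel}
Let $K$ be a simply connected closed $4$-manifold. Suppose it has a Lagrangian immersion into $\C^4$ with $d$ transverse double points and an untwisted $\Theta$-intersection coming from a finger model. Then $K$ has a Lagrangian immersion with $d$ transverse double points.
\end{Proposition}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{Thm:Main}]
Theorem \ref{Thm:EEMS} and Lemma \ref{Lem:Pi1} cover all $K$ with $\pi_1(K)\neq1$. Let $K$ be simply connected, with $b_2(K)=2k$. By \eqref{Eq:Euler} it suffices to find a self-transverse Lagrangian immersion with $k+1$ double points, since exactness is automatic.

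The intersection form of $K$ has signature zero. It is therefore the form of a connected sum $K_0$ of $k$ copies of $S^2\times S^2$ or of the non-trivial $S^2$-bundle over $S^2$, where $K_0=S^4$ if $k=0$.

\emph{Step 1: the manifold $K_0$.} Take a model with $k$ critical points of index $2$ and none of index $3$. Then $h=\phi+1$ is a Lyapunov function. Let $N=K_0$ and let $\iota$ send $B_i$ to a fibre of the $i$-th summand. Then $N^-=S^4$ and $N^+=K_0$. Apply Proposition \ref{Prop:Attach} to the Whitney sphere. Since $h$ is Morse, the $\Theta$-intersection consists of $k$ transverse double points. So $K_0$ has an immersion with $k+1$ double points.

\emph{Step 2: a model for the $h$-cobordism.} Closed simply connected $4$-manifolds with isomorphic intersection forms are $h$-cobordant \cite{Wa}. An $h$-cobordism from $K_0$ to $K$ has a handle decomposition with $m$ handles of index $2$, $m$ of index $3$, and no others, whose incidence matrix is the identity \cite[Section 9.2]{GS}. Let $N$ be its middle level. It contains belt spheres $B_i'$ and attaching spheres $A_j'$, meeting transversely, with $A_j'\cdot B_i'=\delta_{ij}$. Surgery on the $B'_i$ gives $K_0$, and surgery on the $A'_j$ gives $K$.

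Let $r_{ij}$ be the number of negative points of $A_j'\cap B_i'$, and take the finger model with these numbers. Regular neighbourhoods of $A\cup B\subset\tilde M$ and of $\bigcup A'_j\cup\bigcup B'_i\subset N$ are plumbings of trivial disc bundles over $2$-spheres along the same signed graph. So there is an orientation preserving embedding $\iota\colon P\to N$ of an open plumbing with $\iota(A_j)=A_j'$ and $\iota(B_i)=B_i'$.

If $K$ is spin then so is $N$, and we claim that $\iota$ can be made to preserve spin structures. The discrepancy lies in $H^1(P;\Z_2)$. This group is generated by the classes dual to the hypersurfaces $c_z\times D^2$, where $z\in A\cap B$, where $c_z\subset A$ is a circle surrounding the plumbing disc at $z$, and where $D^2$ is the normal fibre. The Dehn twist along $c_z$, times the identity of $D^2$, extends by the identity to a diffeomorphism of $P$ preserving all the spheres. Along an arc crossing $c_z$ its derivative traces the generator of $\pi_1GL^+(4,\R)$. It therefore changes a spin structure by the class dual to $c_z\times D^2$. Composing $\iota$ with such twists proves the claim.

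\emph{Step 3: conclusion.} Now $N^-=K_0$ and $N^+=K$. By Step 1, Lemma \ref{Lem:Lyap} and Proposition \ref{Prop:Attach}, $K$ has an immersion with $k+1$ transverse double points and an untwisted $\Theta$-intersection. Proposition \ref{Prop:Cancel} removes the latter.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Sphere}]
Either condition implies that $K$ has signature zero, and the immersion exists exactly when $s(K)=1$. By Theorem \ref{Thm:Main}, for $\chi(K)\neq-2$ this means that $\pi_1(K)=1$ and $\chi(K)=2$. Equivalently $K$ is a homotopy sphere, that is, $K$ is homeomorphic to $S^4$ \cite{Fr}.
\end{proof}

\section{Cut-off functions, graphs and isotropic discs}\label{Sec:Prelim}

\subsection{Invariant cut-off functions}\label{Sec:Cutoff}
Fix a model and a Lyapunov function $h$. For a compact set $C\subset M$ containing $a\cup b$, let $\widehat C\subset V$ be the complement of the union of the trajectories through $M\setminus C$. It is closed, and it contains every trajectory which is bounded in at least one direction.

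Let $\sigma\colon M\to[0,1]$ equal $1$ near $C$. Extend $\sigma$ to be constant along trajectories, and equal to $1$ on those which miss $M$. The trajectories through a compact subset of $M\setminus(a\cup b)$ form a closed set. So the extension is smooth, equals $1$ near $\widehat C$, and satisfies $\xi\sigma=0$. We call it an \emph{invariant cut-off} for $C$. As $\supp(\sigma|_M)$ shrinks to $C$, the compact sets $\supp\sigma\cap\{\alpha\le h\le\beta\}$ shrink to $\widehat C\cap\{\alpha\leq h\leq\beta\}$.

\subsection{Graphs in four-manifolds}

\begin{Lemma}\label{Lem:Graph}
For an untwisted $\Theta$-intersection, the maps $e_\pm$ agree near $\Theta$ with two disjoint embeddings $\R^4\to K$.
\end{Lemma}

\begin{proof}
Let $e=e_+\sqcup e_-$, and choose an embedding $j\colon\R^4\sqcup\R^4\to K$ with the same behaviour on orientations. We change $j$ by ambient isotopies until it agrees with $e$ near $\Theta\sqcup\Theta$.

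By the disc theorem we may assume that $j=e$ on small Morse balls around the vertices. The remaining parts of the edges are disjoint arcs in the complement of these balls, which is a simply connected $4$-manifold. Their images under $j$ and $e$ are homotopic relative to the ends, hence isotopic by general position. Once the arcs agree, their normal framings differ by a $1$-cochain $o$ on $\Theta\sqcup\Theta$ with values in $\pi_1SO(3)=\Z_2$.

Rotating the ball around a vertex through a full turn changes $o$ by the coboundary of that vertex. If $K$ is spin, then $[o]$ is the difference of the spin structures pulled back by $j$ and $e$. This is zero, so we can make $o=0$. If $K$ is not spin, then $w_2(K)$ is non-zero on some element of $\pi_2(K)$. Adding this element to the homotopy of one arc changes $o$ on that edge alone, so again we can make $o=0$. Uniqueness of tubular neighbourhoods completes the proof.
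\end{proof}

\subsection{Extension along an isotropic disc}

\begin{Lemma}\label{Lem:Extend}
Let $X$ be a symplectic $8$-manifold, $C\subset X$ a compact set, and $E\subset X$ an isotropic disc of dimension $k\in\{2,3\}$, possibly with corners, such that $E\cap C=\pa E$. Let $\Psi$ be a symplectic embedding of a neighbourhood of $C$ into $\C^4$. Let $Y\supset\Psi(C)$ be a compact set covered by countably many submanifolds of dimension at most $4$. Suppose that $\Psi$ maps the points of $\Int E$ near $\pa E$ outside $Y$. If $k=2$, suppose also that the loop $\Psi(\pa E)$ has zero action and that $d\Psi|_{\pa E}$ extends to a symplectic trivialization of $TX|_E$.

Then the germ of $\Psi$ along $C$ extends to a symplectic embedding of a neighbourhood of $C\cup E$, with $\Psi(\Int E)\cap Y=\varnothing$.
\end{Lemma}

\begin{proof}
Extend $d\Psi$ from a collar of $\pa E$ to a symplectic trivialization $F$ of $TX|_E$. For $k=3$ this is possible because $\pi_2U(4)=0$. On the collar, $\Psi$ lifts to an isotropic map into the contact manifold $\C^4\times\R$. The relative $h$-principle for isotropic immersions (\cite{Gr2}, \cite[Chapter 7]{CE}) gives an isotropic immersion $v\colon E\to\C^4$ equal to $\Psi$ near $\pa E$. Moreover $dv$ is homotopic to $F|_{TE}$ through isotropic monomorphisms, relative to a collar. Lifting this homotopy, we may assume that $F|_{TE}=dv$.

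Hamiltonian flows, applied to small embedded pieces of $E$, move interior points in all directions and keep $v$ isotropic. Since $2k<8$ and $k+4<8$, a generic such perturbation makes $v$ an embedding with $v(\Int E)\cap Y=\varnothing$. The relative isotropic neighbourhood theorem extends $\Psi$ and $v$, with derivative $F$, to a symplectic immersion near $C\cup E$. It is injective on this compact set, hence on a neighbourhood of it.
\end{proof}

\section{Attaching the handles}\label{Sec:Attach}

We prove Proposition \ref{Prop:Attach}. Let $f\colon N^-\to\C^4$ be the given immersion.

\subsection{Two-sheeted Lagrangians}
For a function $w\colon V\to\R$ with $0$ as a regular value, put
\[
\Gamma(w)=\{(q,u)\in V\times\R: u^2=w(q)\},\qquad
\ell_w\colon\Gamma(w)\to T^*V,\quad\ell_w(q,u)=u\,dw(q).
\]
Over $\{w>0\}$ the image of $\ell_w$ consists of the graphs of $\pm d(\frac23w^{3/2})$. At a point with $u=0$ the image of $d\ell_w$ is $\ker dw\oplus\R\,dw\subset T_qV\oplus T^*_qV$. So $\ell_w$ is a Lagrangian immersion, and its double points lie exactly over the critical points of $w$ in $\{w>0\}$.

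We use two such functions. The first is $w_0=-1-h$, for which $\ell_{w_0}$ is an embedding. For the second, take an invariant cut-off $\sigma$ for $a\cup b$ and numbers $\delta,\eta\in(0,1)$. Choose $\mu\colon\R\to\R$ with
\[
\mu'<0,\qquad\mu(0)>0,\qquad\mu(t)=-1-t\ \text{ for }t\notin(-1-\eta,\delta).
\]
For fixed $\delta$ we can do this with $|\mu'|$ bounded independently of $\eta$. Put
\[
w=(1-\sigma)w_0+\sigma\mu(h).
\]
Then $\xi w=(\sigma\mu'(h)-1+\sigma)\,\xi h$ is negative off $\Theta$, and $w=\mu(h)>0$ near $\Theta$. So the critical set of $w$ is $\Theta$.

The functions $w$ and $w_0$ agree outside the compact set
\[
S=\supp\sigma\cap\{-1-\eta\leq h\leq\delta\}.
\]
On $S$ both are at most $\eta$, and their differentials are bounded independently of $\eta$. By Section \ref{Sec:Cutoff}, $S$ can be taken arbitrarily close to
\[
D=\widehat{a\cup b}\cap\{-1\leq h\leq0\},
\]
which is the part of the union of the descending manifolds lying in $\{h\geq-1\}$. Choosing first $\sigma$ and $\delta$, and then $\eta$, we can thus arrange the following.
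\begin{itemize}
\item[$(*)$] The parts of $\Gamma(w_0)$ and $\Gamma(w)$ over $S$ lie in any given neighbourhood of $D\times0$, and their images under $\ell_{w_0}$ and $\ell_w$ lie in any given neighbourhood of $D$ in $T^*V$.
\end{itemize}

\subsection{Identifying the two surgeries}\label{Sec:Identify}
The functions $u^2-w_0$ and $u^2-w$ have positive $\tilde\xi$-derivative off $\Theta\times0$. Along any trajectory, $u^2-w_0$ has positive forward limit. Its backward limit is $1$ if the trajectory is bounded backward, and $-\infty$ otherwise. Likewise $u^2-w$ has negative backward limit. Its forward limit is $-\mu(0)$ if the trajectory is bounded forward, and $+\infty$ otherwise. So $\Gamma(w_0)$ is a cross-section for the trajectories which are unbounded backward, and $\Gamma(w)$ is one for those which are unbounded forward. The flow identifies them with $\tilde\phi^{-1}(-2)$ and $\tilde\phi^{-1}(2)$ respectively.

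Let $U\subset V\times\R$ be the complement of the trajectories through $\tilde M\setminus P$. It is an open neighbourhood of the ascending and descending manifolds, and in particular of $D\times0$. By the previous paragraph, $\Gamma(w_0)\cap U$ is $P$ surgered along $B$, and $\Gamma(w)\cap U$ is $P$ surgered along $A$. With $N^\circ=N\setminus\iota(A\cup B)$ we get
\begin{equation}\label{Eq:Npm}
N^-=N^\circ\cup(\Gamma(w_0)\cap U),\qquad N^+=N^\circ\cup(\Gamma(w)\cap U),
\end{equation}
where the gluings use $\iota$ and the flow. Consequently, once the parts in $(*)$ lie in $U$, the manifold $N^+$ is obtained from $N^-$ by replacing the part of $\Gamma(w_0)$ over $S$ with the part of $\Gamma(w)$ over $S$.

\subsection{A chart along $D$}

\begin{Lemma}\label{Lem:Chart}
After composing $f$ with a diffeomorphism of $N^-$, there is a symplectic embedding $\Psi$ of a neighbourhood $T$ of $D\subset T^*V$ into $\C^4$ such that
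\begin{equation}\label{Eq:Chart}
f^{-1}(\Psi(T))=\ell_{w_0}^{-1}(T)\subset\Gamma(w_0)\cap U,\qquad f=\Psi\circ\ell_{w_0}\ \text{ on this set.}
\end{equation}
\end{Lemma}

\begin{proof}
The image of $\ell_{w_0}$ meets $D$ exactly in $D_0=D\cap\{h=-1\}$, a compact union of submanifolds of dimension at most $2$. We may assume that $D_0\times0\subset N^-$ contains no preimage of a double point. Weinstein's neighbourhood theorem then gives $\Psi$ near $D_0$, satisfying \eqref{Eq:Chart}.

We extend $\Psi$ over the descending manifolds one at a time. At each stage we apply Lemma \ref{Lem:Extend} to a disc $E$ in the next descending manifold. The set $C$ consists of the part of $D$ already treated, together with the part of that manifold in $D\setminus\Int E$. We take $Y=f(N^-)\cup\Psi(C)$. Shrinking the domain after each extension preserves \eqref{Eq:Chart}.

The descending manifold of $y_i$ meets $D$ in a closed $2$-disc with boundary $\gamma\subset D_0$. Let $E$ be a slightly smaller disc. The two extra hypotheses of Lemma \ref{Lem:Extend} can be checked on $\gamma$. As $N^-$ is simply connected, the loop $\Psi(\gamma)=f(\gamma\times0)$ has zero action, and the tangent planes of $f$ along it have Maslov index zero. The tangent planes of $\ell_{w_0}$ along $\gamma$ meet the cotangent fibres in subspaces of constant dimension. So they have Maslov index zero relative to the fibres, which extend over the disc. Since $d\Psi$ carries one loop of planes to the other, it has winding number zero, and it extends over the disc.

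The descending manifold of $x_j$ meets $\{h>-1\}$ in an open set which is star-shaped with respect to the flow. All but a compact subset of it lies in the domain of $\Psi$, which now contains $D_0$ and the $2$-discs. Take $E$ to be a closed $3$-ball in the star-shaped set whose interior contains this compact subset. There is no further hypothesis to check.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:Attach}]
Arrange $(*)$ for the neighbourhoods $U$ and $T$. Define an immersion of $N^+$ by $\Psi\circ\ell_w$ on the part of $\Gamma(w)$ over $S$, and by $f$ elsewhere. By Section \ref{Sec:Identify} and \eqref{Eq:Chart}, this is a Lagrangian immersion. Its self-intersections are those of $f$ and those of $\ell_w$.

Near $\Theta$ we have $w=\mu(h)$. Let $g$ be the composite of $h$ with an increasing diffeomorphism of $\R$ which equals $\frac23(\mu(0)^{3/2}-\mu^{3/2})$ near $0$. Then $e_\pm(q)=(q,\mp\sqrt{w(q)})$ satisfy \eqref{Eq:Sheets} near $\Theta$. This is the required $\Theta$-intersection.

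Suppose that $V\subset\R^4$. The flow preserves the orientations and spin structures which cross-sections inherit from $\R^5$. By \eqref{Eq:Npm}, whichever of these structures $\iota$ preserves extends from $\Gamma(w)\cap U$ to $N^+$. The maps $e_\pm$ parametrize the lower and upper graphs in $\Gamma(w)\subset\R^4\times\R$. Hence each has constant behaviour on orientations and pulls the inherited spin structure back to the standard one. A simply connected manifold has at most one spin structure, so the last assertion follows.
\end{proof}

\section{The Whitney trick}\label{Sec:Cancel}

We prove Proposition \ref{Prop:Cancel}. Let $f$, $g$, $\Psi$, $T$ and $e_\pm$ be as in Definition \ref{Def:Theta}, for a finger model with Whitney discs $\Delta_l$. Put
\[
C=a\cup b\cup\bigcup_l\Delta_l,\qquad Q=\widehat C\cap\{g=0\},\qquad
Z=\{t\,dg(q): q\in Q,\ |t|\leq1\}\subset T^*V .
\]
These sets are compact. The flow gives a diffeomorphism from $M\setminus(a\cup b)$ to $\{g=0\}\setminus\Theta$. So $Q$ is the union of $\Theta$ and the disjoint open discs $\Delta_l'$ which correspond to $\Int\Delta_l$.

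\subsection{Enlarging the chart}

\begin{Lemma}\label{Lem:Enlarge}
The data of Definition \ref{Def:Theta} can be chosen so that $e_\pm$ are defined on all of $V$ and $T$ contains $Z$.
\end{Lemma}

\begin{proof}
By Lemma \ref{Lem:Graph}, after shrinking $T$ we may assume that $e_\pm$ are disjoint embeddings of $V$. Perturb them away from $\Theta$ so that $e_\pm(Q)$ contain no preimage of any of the $d$ transverse double points.

Choose closed discs $D_l\subset\Delta_l'$ so large that the part $Z_0$ of $Z$ over $Q\setminus\bigcup\Int D_l$ lies in $T$. Formula \eqref{Eq:Sheets} defines $\Psi$ on the graphs of $\pm dg$ near the discs $\pm dg(D_l)$. The relative form of Weinstein's neighbourhood theorem extends it to a symplectic immersion near
\[
Z_1=Z_0\cup\bigcup_l\bigl(dg(D_l)\cup-dg(D_l)\bigr),
\]
which agrees with the old $\Psi$ near $Z_0$. This map is injective on $Z_1$. Indeed, it is injective on $Z_0$, and $e_\pm(D_l)$ contain no preimage of a self-intersection. Moreover $f(e_\pm(q))$ lies in $\Psi(T)$ only if $\pm dg(q)\in T$, and then it equals $\Psi(\pm dg(q))$. Hence the conditions of Definition \ref{Def:Theta} hold for a small neighbourhood of $Z_1$.

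The part of $Z$ over $D_l$ is a $3$-ball $E_l\cong D_l\times[-1,1]$, and $E_l\cap Z_1=\pa E_l$. Since $g$ vanishes on $D_l$, this ball lies in the conormal bundle of $D_l$, so it is isotropic. Its interior misses the graphs of $\pm dg$. Apply Lemma \ref{Lem:Extend} to the $E_l$ in turn, with $Y$ the union of $f(K)$ and the image of the part of $Z$ already treated. We get a symplectic embedding near $Z$ for which $\Psi(\Int E_l)$ misses $f(K)$. Any small enough neighbourhood $T$ of $Z$ now has the required properties.
\end{proof}

\subsection{Removing the critical set}

\begin{Lemma}\label{Lem:Block}
Let $C'\subset M$ be a compact $3$-dimensional submanifold with $C$ in its interior. Let $\epsilon>0$ and $R=\widehat{C'}\cap\{|g|\leq\epsilon\}$. Then there is a function $g_R$ on $R$ which has no critical points and equals $g$ near $\pa R$.
\end{Lemma}

\begin{proof}
The set $R$ is a compact cobordism with bottom $\{g=-\epsilon\}$ and top $\{g=\epsilon\}$. Its side $\pa C'\times[-\epsilon,\epsilon]$ is made of trajectories, and $\Theta\subset\Int R$.

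We first give $R$ a Morse function. Let $\sigma'$ be an invariant cut-off for $a\cup b$ with $\supp(\sigma'|_M)\subset\Int C'$. Choose $\zeta\colon\R\to\R$ which vanishes on $[-\epsilon/4,\epsilon/4]$, has positive derivative elsewhere, and equals the identity for $|t|\geq\epsilon/2$. The function $g+\sigma'(\zeta(g)-g)$ vanishes near $\Theta$. Its $\xi$-derivative is non-negative, and is zero only on a compact subset of $\Int R$. Let $\beta$ equal $1$ near that subset and have compact support in $\Int R$. For small $c>0$,
\[
\psi=g+\sigma'(\zeta(g)-g)+c\beta\phi
\]
is a Morse function with gradient-like field $\xi$. It equals $g$ near $\pa R$ and $c\phi$ near $\Theta$. The flow identifies its level $\{\psi=0\}$ with $C'$, and the descending and ascending spheres in that level with the $a_j$ and $b_i$.

The Whitney discs lie in $\Int C'$. So we can undo the finger moves by changing $\xi$ in $\Int R$ \cite[Lemma 4.7]{Mi}. Then $y_i$ and $x_j$ are joined by exactly $\delta_{ij}$ trajectories, which are transverse. By rearrangement and the first cancellation theorem \cite[Theorems 4.1 and 5.4]{Mi}, a further change in $\Int R$ gives a field $\xi'$ all of whose trajectories run from the bottom to the top. The side of $R$ plays no role in these arguments.

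Thus $R$ is a product along $\xi'$. Interpolation along the trajectories gives a function which has positive $\xi'$-derivative and equals $g$ near the top and the bottom. Near the side we have $\xi'=\xi$, and there we patch this function with $g$ by a $\xi'$-invariant cut-off.
\end{proof}

\begin{Lemma}\label{Lem:Remove}
For every open neighbourhood $T$ of $Z$ there are a compact set $S\subset V$ and a function $g'\colon V\to\R$ without critical points, such that $g'=g$ outside $S$ and the graphs of $\pm dg$ and $\pm dg'$ over $S$ lie in $T$.
\end{Lemma}

\begin{proof}
By Section \ref{Sec:Cutoff} there are an invariant cut-off $\sigma$ for $C$ and a number $\delta>0$ such that, with $S=\supp\sigma\cap\{|g|\leq\delta\}$,
\begin{equation}\label{Eq:Segments}
t\,dg(q)\in T\qquad\text{for all }q\in S\text{ and }|t|\leq1+\delta.
\end{equation}
Let $\epsilon>0$ be small compared with $\delta^2$. For each $\lambda\in(0,1)$ there is a function $\nu\colon\R\to\R$ with
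\[
0<\nu'\leq1+\delta,\qquad|\nu(t)-t|\leq3\epsilon,\qquad
\nu(t)=\begin{cases}\lambda t&\text{for }|t|\leq2\epsilon,\\ t&\text{for }|t|\geq\delta.\end{cases}
\]
Put $g_1=g+\sigma(\nu(g)-g)$. Then
\[
dg_1=(1-\sigma+\sigma\nu'(g))\,dg+(\nu(g)-g)\,d\sigma .
\]
The first coefficient lies in $(0,1+\delta]$, and the second is at most $3\epsilon$ in absolute value. By \eqref{Eq:Segments} we can fix $\epsilon$ so that, for every $\lambda$, the graphs of $\pm dg_1$ over $S$ lie in $T$. Since $\xi\sigma=0$, we also have $\xi g_1>0$ off $\Theta$.

Choose $C'$ as in Lemma \ref{Lem:Block} with $\sigma=1$ near $C'$, and let $R\subset S$ and $g_R$ be as in that lemma. They do not depend on $\lambda$, and $g_1=\lambda g$ near $R$. Define $g'=\lambda g_R$ on $R$ and $g'=g_1$ elsewhere. This function is smooth and has no critical points. By \eqref{Eq:Segments}, $T$ contains the zero section over $R$. So for small $\lambda$ it also contains the graphs of $\pm\lambda\,dg_R$.
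\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:Cancel}]
Take $T$ from Lemma \ref{Lem:Enlarge}, and then $S$ and $g'$ from Lemma \ref{Lem:Remove}. Redefine $f$ on $e_\pm(S)$ by
\[
f(e_\pm(q))=\Psi(\pm dg'(q)).
\]
The result is a Lagrangian immersion of the same manifold $K$. It agrees with $f$ outside $\Psi(T)$. Inside $\Psi(T)$ it consists of the graphs of $dg'$ and $-dg'$, and these are disjoint because $g'$ has no critical points.
\end{proof}

\section{Degenerate double points}\label{Sec:Degenerate}

In this section $n\geq3$. We identify $\C^n\setminus0$ with the symplectization of $S^{2n-1}$, and write $\Lambda=\R^n\cap S^{2n-1}$.

\subsection{Stabilizations and caps}
Choose a contact chart $J^1\R^{n-1}\subset S^{2n-1}$ in which the front of $\Lambda$ consists of two sheets meeting along a cusp edge. After a contact isotopy of the chart, the sheets over the unit ball are $z=k(x)$ and $z=k(x)+1$ for some function $k$. Let $\psi\geq0$ have compact support in the open unit ball and have $1$ as a regular value. Suppose that $U=\{\psi\geq1\}$ is non-empty. Replacing the lower sheet by $z=k+\psi$ gives the \emph{$U$-stabilization} $\Lambda^U$. We use two known facts.
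\begin{enumerate}
\item[(A)] $\Lambda^U$ is loose. There is a self-transverse immersed Lagrangian cylinder in $\C^n\setminus0$ which is the cone on $\Lambda^U$ near $0$ and the cone on $\Lambda$ near infinity. Its self-intersection index is $\pm\chi(U)$, with sign depending only on $n$ \cite[Sections 2 and 3.1]{EEMS}.
\item[(B)] Consider a proper self-transverse exact Lagrangian immersion $K\setminus\{p\}\to\C^n\setminus0$ which near $p$ is the cone, with vertex $0$, on a loose Legendrian. If its self-intersection index is zero, then it is Hamiltonian regularly homotopic, with compact support, to an embedding \cite[Theorem 2.3]{EM}.
\end{enumerate}
The index is the signed count of double points if $n$ is even and the source is orientable, and is their parity otherwise. The width hypothesis which \cite{EM} requires for $n=3$ holds because the image is bounded.

\subsection{A filling with one double point}
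The following construction is in the spirit of Takens' fusion of critical points \cite{Ta}.

\begin{Lemma}\label{Lem:Plane}
There is a Lagrangian immersion $\R^n\to\C^n$ which is the cone on $\Lambda^U$ outside a compact set and identifies exactly one pair of points.
\end{Lemma}

\begin{proof}
The symplectization of the chart is $T^*(\R^{n-1}\times\R_{>0})$. In base coordinates $(x,r)$, the cylinder over a sheet $z=z(x)$ is the graph of $d(rz(x))$. Start with the plane $\R^n\subset\C^n$, and replace the function $rk$ of the lower sheet by $rk+F$. Here $F$ should vanish for small $r$ and for $|x|$ near $1$, and should equal $r\psi$ for large $r$. The double points then correspond to the critical points of $F-r$. We construct $F$ so that there is exactly one.

Put $\tau=r-1$. Take a smooth $\kappa\colon(0,\infty)\to(0,1]$ with $\kappa(\tau)=\tau$ for $\tau\leq\frac12$ and $\kappa(\tau)=1$ for $\tau\geq1$. Define
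\[
G_0(x,\tau)=\begin{cases}-\tau&\text{for }\tau\leq0,\\ \tau\bigl(\psi(x/\kappa(\tau))-1\bigr)&\text{for }\tau>0.\end{cases}
\]
Away from the origin, $G_0$ is smooth and has no critical points. For $\tau>0$ this is seen in the coordinates $(x/\kappa(\tau),\tau)$, using that $1$ is a regular value of $\psi$. On the ball of radius $\frac12$ about the origin, $G_0$ is homogeneous of degree one.

Let $\rho$ be a non-decreasing function of the distance to the origin which vanishes to infinite order at the origin, is positive elsewhere, and equals $1$ at distance at least $\frac14$. Then $G=\rho G_0$ is smooth, and the origin is its only critical point. Indeed, in the punctured ball the radial derivative of $G$ is non-zero where $G_0\neq0$, and $dG=\rho\,dG_0\neq0$ where $G_0=0$.

Set $F=G+\tau$ for $r\leq2$, so that $F-r=G-1$ there. For $r\geq2$ set $F=\gamma(r)\psi(x)$, where $\gamma(r)=r-1$ near $r=2$ and $\gamma(r)=r$ for large $r$. Choose $\gamma'$ so close to $1$ that $1/\gamma'$ is always a regular value of $\psi$. Then $F-r$ has no critical points with $r\geq2$.
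\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Degenerate}]
Take a self-transverse exact Lagrangian immersion $f_0\colon K\to\C^n$. We may assume that $f_0^{-1}(0)=\{p\}$ and that the image agrees with $\R^n$ near $0$. Replace a small disc around $p$ by a rescaled copy of the cylinder in (A). This changes the self-intersection index by $\pm\chi(U)$. Since $n-1\geq2$, every integer is the Euler characteristic of some non-empty $U$, so we can make the index zero.

By (B) there is an exact Lagrangian embedding of $K\setminus\{p\}$ which is the cone on $\Lambda^U$ near $0$. In a small ball around $0$, replace this cone by a rescaled copy of the immersion of Lemma \ref{Lem:Plane}. The result is a Lagrangian immersion of $K$ which identifies exactly one pair of points. Both replacements preserve exactness, since the inserted pieces and the spheres along which they are glued are simply connected.
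\end{proof}

\begin{thebibliography}{EEMS}
\bibitem[Ab]{Ab} M.~Abouzaid, \emph{Framed bordism and Lagrangian embeddings of exotic spheres}, Ann. of Math. 175 (2012).
\bibitem[AG]{AG} D.~\'Alvarez-Gavela, \emph{Framed bordism of Lagrangian homotopy spheres via generating functions}, arXiv:2606.02409.
\bibitem[BH]{BH} R.~\.I.~Baykur and N.~Hamada, \emph{Exotic 4-manifolds with signature zero}, arXiv:2305.10908.
\bibitem[BST]{BST} F.~Bourgeois, J.~Sabloff and L.~Traynor, \emph{Lagrangian cobordisms via generating families: construction and geography}, Algebr. Geom. Topol. 15 (2015).
\bibitem[BHS]{BHS} L.~Buhovsky, V.~Humili\`ere and S.~Seyfaddini, \emph{A $C^0$ counterexample to the Arnold conjecture}, Invent. Math. 213 (2018).
\bibitem[CE]{CE} K.~Cieliebak and Y.~Eliashberg, \emph{From Stein to Weinstein and back}, Amer. Math. Soc., 2012.
\bibitem[Co]{Co} C.~Conley, \emph{Isolated invariant sets and the Morse index}, Amer. Math. Soc., 1978.
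\bibitem[DR]{DR} G.~Dimitroglou Rizell, \emph{Legendrian ambient surgery and Legendrian contact homology}, J. Symplectic Geom. 14 (2016).
\bibitem[EEMS]{EEMS} T.~Ekholm, Y.~Eliashberg, E.~Murphy and I.~Smith, \emph{Constructing exact Lagrangian immersions with few double points}, Geom. Funct. Anal. 23 (2013); arXiv:1303.0588.
\bibitem[ES1]{ES1} T.~Ekholm and I.~Smith, \emph{Exact Lagrangian immersions with a single double point}, J. Amer. Math. Soc. 29 (2016); arXiv:1111.5932.
\bibitem[ES2]{ES2} T.~Ekholm and I.~Smith, \emph{Exact Lagrangian immersions with one double point revisited}, Math. Ann. 358 (2014); arXiv:1211.1715.
\bibitem[EM]{EM} Y.~Eliashberg and E.~Murphy, \emph{Lagrangian caps}, Geom. Funct. Anal. 23 (2013); arXiv:1303.0586.
\bibitem[Fr]{Fr} M.~Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. 17 (1982).
\bibitem[GS]{GS} R.~Gompf and A.~Stipsicz, \emph{4-manifolds and Kirby calculus}, Amer. Math. Soc., 1999.
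\bibitem[Gr1]{Gr1} M.~Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. 82 (1985).
\bibitem[Gr2]{Gr2} M.~Gromov, \emph{Partial differential relations}, Springer, 1986.
\bibitem[Mi]{Mi} J.~Milnor, \emph{Lectures on the $h$-cobordism theorem}, Princeton Univ. Press, 1965.
\bibitem[Mu]{Mu} E.~Murphy, \emph{Loose Legendrian embeddings in high dimensional contact manifolds}, arXiv:1201.2245.
\bibitem[OA]{OA} OpenAI, \emph{Exotic four-spheres detected by Khovanov homology}, preprint, December 4, 2026.
\bibitem[Ta]{Ta} F.~Takens, \emph{The minimal number of critical points of a function on a compact manifold and the Lusternik--Schnirelman category}, Invent. Math. 6 (1968).
\bibitem[Wa]{Wa} C.~T.~C.~Wall, \emph{On simply-connected 4-manifolds}, J. London Math. Soc. 39 (1964).
\end{thebibliography}

\end{document}
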